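\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[An Alexandrov-type theorem for crystals]{An Alexandrov-type theorem for arbitrary convex surface tensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Heintze--Karcher inequality, with its equality case, for Lipschitz
domains and an arbitrary convex surface tension, crystalline ones included.
It follows that a Lipschitz domain which is critical for the surface energy at
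fixed volume is a finite union of equal Wulff shapes. This proves, in the class
of Lipschitz domains and in every dimension, a conjecture of Delgadino, Maggi,
Mihaila and Neumayer. For every norm, we also classify the equilibria in a radial
potential well and the closed $\lambda$-self-expanders.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Alexandrov \cite{Alexandrov}, spheres are the only closed connected
embedded hypersurfaces of $\R^{m+1}$ with constant mean curvature. Besides the
proof by reflection there is an integral one, due to Ros \cite{Ros} and
Montiel--Ros \cite{MontielRos}, in which the inequality of Heintze and Karcher
\cite{HK} is compared with Minkowski's identity. Brendle \cite{Brendle} carried
this method to warped products. Recently Bai--Xia \cite{BaiXia} and
Johne--Silini \cite{JohneSilini} extended it to spaces with a radial density.

This paper concerns the corresponding question for crystals. Let $m\ge1$ and let
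$K\subset\R^{m+1}$ be a compact convex set with the origin in its interior. Its
support function and its gauge are
\[
F(\xi)=\max_{z\in K}\ip{z}{\xi},\qquad \rho(x)=\min\{t\ge0: x\in tK\}.
\]
Every convex, positively one-homogeneous function which is positive away from the
origin arises as such an $F$. It is called a \emph{surface tension}, and it is
\emph{crystalline} if $K$ is a polytope. The surface energy of a set $E$ of finite
perimeter is
\[
P(E)=\int_{\partial^*E}F(\nu)\,d\sigma ,
\]
where $\nu$ is the outer unit normal and $\sigma$ is $m$-dimensional Hausdorff
measure. Wulff's theorem \cite{Taylor,FonsecaMuller} says that the minimizers of
$P$ at fixed volume are the \emph{Wulff shapes}
\[
\W(a,r)=\{x:\rho(x-a)<r\}.
\]

The energy $P$ need not be differentiable, but it has one-sided derivatives. A set
$\Omega$ is called \emph{critical at fixed volume} if
\begin{equation}\label{eq:critical}
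\frac{d}{dt}\Big|_{t=0^+}P(\Phi_t(\Omega))\ge0
\end{equation}
for every smooth family of diffeomorphisms $\Phi_t$ of $\R^{m+1}$ with
$\Phi_0=\mathrm{id}$ and $|\Phi_t(\Omega)|=|\Omega|$. Delgadino, Maggi, Mihaila and
Neumayer \cite{DMMN} conjectured that, for every convex $F$, the critical sets of
finite perimeter and finite volume are unions of Wulff shapes.

When $F$ is smooth and uniformly elliptic, this was proved for smooth domains by
He, Li, Ma and Ge \cite{HLMG}. Delgadino and Maggi \cite{DM} proved it for all
sets of finite perimeter when $K$ is a ball. De Rosa, Kolasi\'nski and Santilli
\cite{DKS} treated elliptic norms of class $C^{2,\alpha}$ and sets whose reduced
boundary is closed up to a null set; see \cite{SilvaPoggesi} for recent
quantitative results in the elliptic case. Much less is known without smoothness
and ellipticity. Morgan \cite{Morgan} settled the case of closed curves in the plane. In
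higher dimensions, the crystalline theorem of \cite{DMMN} applies to limits of smooth sets
which are almost critical for smooth approximations of $F$, at a rate tied to the
ellipticity constants. Such an approximation is not known to exist for a
given critical set. To our knowledge, the crystalline problem for $m\ge2$ was open even for
domains bounded by an embedded Lipschitz hypersurface.

By a \emph{Lipschitz domain} we mean a nonempty bounded open set, possibly
disconnected, which near each boundary point is the subgraph of a Lipschitz
function in suitable orthonormal coordinates. This is the natural counterpart of
Alexandrov's class of hypersurfaces, since Wulff shapes have no further regularity
in general. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $F$ be any convex surface tension on $\R^{m+1}$. A Lipschitz domain is critical
at fixed volume if and only if it is a finite union of Wulff shapes of the same
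radius with pairwise disjoint closures.
\end{theorem}

No smoothness, strict convexity or symmetry of $K$ is assumed. The Lipschitz
hypothesis is used in an essential way in Lemma \ref{lem:extension}, and we do not
prove the conjecture for general sets of finite perimeter.

The method also applies to nonconstant curvature. Let $\Omega$ be a Lipschitz domain
and $\Sigma=\partial\Omega$. A \emph{Cahn--Hoffman field} is a Borel map
$z:\Sigma\to K$ with $\ip{z}{\nu}=F(\nu)$ almost everywhere; compare \cite{BNP}. We
say that \emph{$\Sigma$ has mean curvature $H\in L^\infty(\Sigma)$} if there is a
Cahn--Hoffman field $z$ such that
\begin{equation}\label{eq:H}
\int_\Sigma\bigl(F(\nu)\dv X-\ip{D_zX}{\nu}\bigr)\,d\sigma
=\int_\Sigma H\ip{X}{\nu}\,d\sigma
\end{equation}
for all smooth vector fields $X$ on $\R^{m+1}$. For smooth $F$ and $\Sigma$ this means
$z=\nabla F(\nu)$ and $H=\dv_\Sigma z$. In general neither $z$ nor $H$ is unique, and
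our results hold for any admissible pair.

\begin{theorem}\label{thm:radial}
Assume $K=-K$, and let $f$ be continuous and nonincreasing on $[0,\infty)$. If the
boundary of a Lipschitz domain $\Omega$ has mean curvature $H=f(\rho)$, then $\Omega$
is a finite union of Wulff shapes. If $f$ is strictly decreasing, then $\Omega$ is a
single Wulff shape centered at the origin.
\end{theorem}

By Lemma \ref{lem:EL}, this classifies the Lipschitz critical points at fixed volume of
$P(\Omega)+\int_\Omega\psi(\rho)\,dx$ for every continuous nondecreasing $\psi$.

\begin{theorem}\label{thm:expander}
Assume $K=-K$. If the boundary of a Lipschitz domain $\Omega$ has mean curvature $H$ with
\[
H+\frac{\ip{x}{\nu}}{2F(\nu)}=\lambda
\]
for a constant $\lambda$, then $\Omega$ is a Wulff shape centered at the origin.
\end{theorem}

When $K$ is the unit ball and $\Sigma$ is smooth, Theorem \ref{thm:expander} is the
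theorem of \cite{BaiXia,JohneSilini} on $\lambda$-self-expanders. All three results rest on
the following Heintze--Karcher inequality. We write $d\sigma_F=F(\nu)\,d\sigma$.

\begin{theorem}\label{thm:HK}
Let $F$ be any convex surface tension and $\Omega$ a Lipschitz domain. Suppose that
$\Sigma=\partial\Omega$ has mean curvature $H\in L^\infty(\Sigma)$ with $H>0$ almost
everywhere. Then
\begin{equation}\label{eq:HK}
\int_\Sigma\frac{m}{H}\,d\sigma_F\ge(m+1)|\Omega| .
\end{equation}
Equality holds if and only if every component of $\Omega$ is a Wulff shape $\W(a,r)$
and $H=m/r$ almost everywhere on its boundary.
\end{theorem}

For smooth elliptic $F$, inequality \eqref{eq:HK} is contained in \cite{HLMG,DKS}.

Our scheme resembles that of Bai and Xia \cite{BaiXia}, which builds on Brendle
\cite{Brendle}. One moves $\Sigma$ inward with normal speed equal to the function that
appears in the Minkowski identity, and estimates the Jacobian of this flow. The resulting
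inequality then has the same two sides as the identity. Here the speed is $F(\nu)$, so the
flow follows the geodesics of the Finsler metric $\rho$; for smooth elliptic $F$ it is the
flow of \cite{HLMG}.

For a general $F$ the field $z$ is only measurable, so the flow has no Jacobian and
$\Sigma$ has no principal curvatures. Three steps overcome this. First, we extend the single
field $z$ off $\Sigma$ by translation in finitely many directions. The extensions disagree,
but the error tends to zero in the mean over thin collars. Second, this is enough to
approximate $\Omega$ by sets whose mean curvature, for smooth approximations of $F$, is almost
at least $H$ except on a part that sweeps out little volume. These sets solve an obstacle
problem with a penalization of the kind introduced in \cite{ATW}. Third, we estimate the volume of
\emph{every} inner parallel set of $\Omega$. This estimate survives the limit, and it yields
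rigidity with no appeal to umbilicity.

Section \ref{sec:2} contains the Euler--Lagrange equation, the Minkowski formulas and the
extension of $z$. In Section \ref{sec:3} we study the inward flow and prove the volume
estimate. The four theorems are proved in Section \ref{sec:4}, and Appendix \ref{app} works
out an example.

\section{Lipschitz hypersurfaces with convex surface tension}\label{sec:2}

Throughout, $\Omega$ is a Lipschitz domain and $\Sigma=\partial\Omega$. The components of
$\Omega$ are finite in number and have disjoint closures, so \eqref{eq:H} restricts to each
of them. We use $\ip{x}{\xi}\le\rho(x)F(\xi)$ and the subadditivity of $\rho$ without comment.
For sets of finite perimeter we refer to \cite{Maggi}.

Cover $\Sigma$ by finitely many cylinders $U_i=B_i\times(-b_i,b_i)$, each with its own
orthonormal coordinates $(x',x_{m+1})$, such that
\[
\Omega\cap U_i=\{x\in U_i: x_{m+1}<\gamma_i(x')\},\qquad
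\gamma_i \text{ Lipschitz},\quad |\gamma_i|<b_i/2 .
\]
Put $\pi_i(x)=(x',\gamma_i(x'))$. On the graph, $\nu\,d\sigma=(-\nabla\gamma_i,1)\,dx'$. Fix
nonnegative $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i\le1$ everywhere and $\sum\chi_i=1$ near
$\Sigma$.

For smooth vector fields $X,Z$, the divergence of $Z\dv X-D_ZX$ is symmetric in $X$ and $Z$.
Hence
\begin{equation}\label{eq:sym}
\int_\Sigma\bigl(\ip{Z}{\nu}\dv X-\ip{D_ZX}{\nu}\bigr)d\sigma
=\int_\Sigma\bigl(\ip{X}{\nu}\dv Z-\ip{D_XZ}{\nu}\bigr)d\sigma .
\end{equation}
Taking $Z=(x-a)/r$ shows that $\partial\W(a,r)$ has mean curvature $m/r$. The divergence
theorem for the same field gives
\begin{equation}\label{eq:PW}
P(\W(a,r))=(m+1)|K|\,r^m .
\end{equation}

\begin{lemma}\label{lem:EL}
Let $\psi$ be continuous on $\R^{m+1}$. Then $\Omega$ is critical at fixed volume for
$P(\Omega)+\int_\Omega\psi\,dx$ if and only if $\Sigma$ has mean curvature $\lambda-\psi$ for some
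constant $\lambda$.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the set of Cahn--Hoffman fields. It is a nonempty, convex and weakly compact
subset of $L^2(\Sigma;\R^{m+1})$. Denote the left side of \eqref{eq:H} by $L_z(X)$. If $\Phi_t$ has
initial velocity $X$, then
\[
P(\Phi_t(\Omega))=\int_\Sigma F\bigl((\operatorname{cof}D\Phi_t)\nu\bigr)d\sigma,\qquad
\operatorname{cof}D\Phi_t=I+t\bigl((\dv X)I-DX^T\bigr)+O(t^2).
\]
The one-sided derivative of $F$ at $\nu$ in a direction $\xi$ is the maximum of $\ip{z}{\xi}$ over
those $z\in K$ with $\ip{z}{\nu}=F(\nu)$. By dominated convergence and measurable selection,
\[
\frac{d}{dt}\Big|_{t=0^+}P(\Phi_t(\Omega))=\max_{z\in\mathcal Z}L_z(X).
\]
If $\Sigma$ has mean curvature $\lambda-\psi$ and the volume is preserved, the right derivative of the
total energy is therefore at least $\lambda\int_\Sigma\ip{X}{\nu}d\sigma=0$.

Conversely, let $\Omega$ be critical and let $X$ be smooth with compact support. Take
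$\Phi_t=c(t)(\mathrm{id}+tX)$, where the number $c(t)$ restores the volume. Then
$c'(0)=-\int_\Sigma\ip{X}{\nu}d\sigma/((m+1)|\Omega|)$. Criticality gives
$\max_{z\in\mathcal Z}\Lambda_z(X)\ge0$, where
\[
\Lambda_z(X)=L_z(X)-\int_\Sigma(\lambda-\psi)\ip{X}{\nu}d\sigma,\qquad
\lambda=\frac{mP(\Omega)+\int_\Sigma\psi\ip{x}{\nu}d\sigma}{(m+1)|\Omega|}.
\]
Given $X_1,\dots,X_k$, the set $\{(\Lambda_z(X_1),\dots,\Lambda_z(X_k)):z\in\mathcal Z\}$ is compact
and convex in $\R^k$. It contains the origin, since otherwise a linear combination $X$ of the $X_i$
would satisfy $\max_z\Lambda_z(X)<0$. By the finite intersection property, some $z\in\mathcal Z$ has
$\Lambda_z(X)=0$ for all $X$.
\end{proof}

From now on $\Sigma$ has mean curvature $H\in L^\infty(\Sigma)$, and $z$ is a field satisfying
\eqref{eq:H}. Set
\[
S=\frac{\ip{x}{\nu}}{F(\nu)},\qquad\text{so that}\qquad \int_\Sigma S\,d\sigma_F=(m+1)|\Omega| .
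\]
The second part of the next lemma is an anisotropic form of the weighted Minkowski formulas used
by Kwong, Lee and Pyo \cite{KLP}.

\begin{lemma}[Minkowski formulas]\label{lem:Mink}
We have
\begin{equation}\label{eq:Mink}
\int_\Sigma(m-HS)\,d\sigma_F=0 .
\end{equation}
If $K=-K$, then $|S|\le\rho$, and for every smooth nondecreasing function $\theta$,
\begin{equation}\label{eq:wMink}
\int_\Sigma\Bigl[\theta(\rho)(m-HS)+\theta'(\rho)\bigl(\rho-|S|\bigr)\Bigr]d\sigma_F\le0 .
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{eq:Mink} is \eqref{eq:H} with $X=x$. Let $K=-K$, so that $\rho$ is a norm and
$|S|\le\rho$. Let $\rho_k$ be mollifications of $\rho$, and take $X=\theta(\rho_k)x$. Then
\[
F(\nu)\dv X-\ip{D_zX}{\nu}
=F(\nu)\Bigl[m\theta(\rho_k)+\theta'(\rho_k)\bigl(\ip{x}{\nabla\rho_k}-S\ip{z}{\nabla\rho_k}\bigr)\Bigr].
\]
Since $\rho_k$ is convex, $\ip{x}{\nabla\rho_k}\ge\rho_k(x)-\rho_k(0)$. Since $\rho_k$ is $1$-Lipschitz
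for the norm $\rho$, we have $|\ip{z}{\nabla\rho_k}|\le1$. Insert these bounds in \eqref{eq:H} and let
$k\to\infty$.
\end{proof}

\begin{lemma}[Extension of the Cahn--Hoffman field]\label{lem:extension}
There is a compactly supported Borel field $Z:\R^{m+1}\to K$, with distributional divergence in
$L^\infty$, that has the following properties.
\begin{enumerate}
\item[(a)] $\int_E\dv Z\,dx\le P(E)$ for every set $E$ of finite perimeter, with equality for
$E=\Omega$.
\item[(b)] There is $C=C(\Omega)$ such that, for every $h\in C_c(\R^{m+1})$,
\[
\limsup_{t\to0}\frac1t\int_{\{\dist(\cdot,\Sigma)<t\}}|\dv Z-h|\,dx\le C\|H-h\|_{L^1(\Sigma)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $U_i$ put $z_i=z\circ\pi_i$ and $H_i=H\circ\pi_i$. These do not depend on $x_{m+1}$. Given
$\eta\in C_c^\infty(B_i)$, apply \eqref{eq:H} to a field supported in $U_i$ which equals
$\eta(x')e_{m+1}$ near the graph. This gives
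\begin{equation}\label{eq:chart}
-\int_{B_i}\ip{z_i'}{\nabla\eta}\,dx'=\int_{B_i}H_i\,\eta\,dx' ,
\end{equation}
where $z_i'$ is the horizontal part of $z_i$. Thus $\dv z_i=H_i$ in $U_i$. By mollification,
\eqref{eq:chart} also holds for Lipschitz $\eta$ with compact support. Define
\[
Z=\sum_i\chi_iz_i .
\]
Then $Z$ takes values in $K$, because $K$ is convex and contains the origin, and
\[
\dv Z=\sum_i\bigl(\chi_iH_i+\ip{\nabla\chi_i}{z_i}\bigr)\in L^\infty .
\]

(a) Mollifications of $Z$ take values in $K$, so the inequality follows from the divergence
theorem. For the equality, use \eqref{eq:chart} with
$\eta(x')=\int_{-b_i}^{\gamma_i(x')}\chi_i(x',t)\,dt$. We obtain
\[
\int_\Omega\chi_iH_i\,dx
=-\int_{B_i}(\chi_i\circ\pi_i)\ip{z_i'}{\nabla\gamma_i}\,dx'-\int_\Omega\ip{z_i'}{\nabla'\chi_i}\,dx .
\]
Add $\int_\Omega\ip{\nabla\chi_i}{z_i}\,dx$ to both sides and integrate the vertical derivative of
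$\chi_i$. The result is
\[
\int_\Omega\dv(\chi_iz_i)\,dx=\int_{B_i}(\chi_i\circ\pi_i)\ip{z_i}{(-\nabla\gamma_i,1)}\,dx'
=\int_\Sigma\chi_i\,d\sigma_F .
\]
Now sum over $i$.

(b) Let $w$ be any continuous vector field with compact support. Near $\Sigma$ we have
$\sum\nabla\chi_i=0$, and so
\[
\dv Z-h=\sum_i\chi_i(H_i-h)+\sum_i\ip{\nabla\chi_i}{z_i-w}.
\]
For small $t$, a point $x\in\operatorname{supp}\chi_i$ with $\dist(x,\Sigma)<t$ satisfies
$|x-\pi_i(x)|\le Ct$. By Fubini's theorem and the uniform continuity of $h$ and $w$, the upper limit in
(b) is at most
\[
C\|H-h\|_{L^1(\Sigma)}+C\|z-w\|_{L^1(\Sigma)} .
\]
The last term can be made arbitrarily small by the choice of $w$.
\end{proof}

For an open set $G$ of finite measure, define the distance to the complement and the length of the
longest normal ray through $y$ by
\begin{equation}\label{eq:uT}
u_G(y)=\min_{x\notin G}\rho(x-y),\qquad
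T_G(y)=\max\bigl\{u_G(a):\ u_G(a)=u_G(y)+\rho(y-a)\bigr\}.
\end{equation}
We always have $u_G(a)\le u_G(y)+\rho(y-a)$, and $\W(a,u_G(a))\subset G$. Both functions are bounded,
$u_G$ is Lipschitz, and $T_G$ is upper semicontinuous. For $x\in\partial G$, the number $T_G(x)$ is the
radius of the largest Wulff shape in $G$ that has $x$ on its boundary, or zero if there is none.

\begin{lemma}\label{lem:layer}
If $f\ge0$ is bounded and upper semicontinuous on $\R^{m+1}$, then
\[
\limsup_{s\to0}\frac1s\int_{\Omega\cap\{u_\Omega\le s\}}f\,dx\le\int_\Sigma f\,d\sigma_F .
\]
\end{lemma}

\begin{proof}
It suffices to treat $\chi_if$. Let $s$ be small and let $y\in\Omega\cap\operatorname{supp}\chi_i$ satisfy
$u_\Omega(y)\le s$. Then $y+sk\in U_i\setminus\Omega$ for some $k\in K$. Therefore
\[
0<\gamma_i(y')-y_{m+1}\le s\,w_s(y'),\qquad
w_s(y')=\max_{k\in K}\Bigl(k_{m+1}-\frac{\gamma_i(y'+sk')-\gamma_i(y')}{s}\Bigr).
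\]
The functions $w_s$ are uniformly bounded. They converge to $F(-\nabla\gamma_i,1)$ wherever $\gamma_i$ is
differentiable. Integrate first in $y_{m+1}$ and apply Fatou's lemma.
\end{proof}

\section{Inward normal flows under the Finsler metric $\rho$}\label{sec:3}

For $t_0,T\ge0$ and $\beta\in\R$ put
\[
I(t_0,T,\beta)=\int_{t_0}^{\max\{T,t_0\}}\Bigl(1-\frac{t\beta}{m}\Bigr)_+^m\,dt .
\]
This function is continuous, nondecreasing in $T$ and nonincreasing in $\beta$. The aim of this section is
the following estimate, in which $H$ may have either sign.

\begin{proposition}\label{prop:volume}
Let $K$ be arbitrary and let $\Sigma$ have mean curvature $H\in L^\infty(\Sigma)$. Then, for every $t_0\ge0$,
\[
|\{u_\Omega>t_0\}|\le\int_\Sigma I(t_0,T_\Omega,H)\,d\sigma_F .
\]
\end{proposition}

We call $K$ \emph{regular} if $\partial K$ is smooth with positive Gauss curvature. Then $F$ and $\rho$ are
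smooth away from the origin, $D^2F(p)$ is positive definite on $p^\perp$, and
\begin{equation}\label{eq:dual}
D^2F(p)\,p=0,\qquad \nabla\rho(\nabla F(p))=\frac{p}{F(p)} .
\end{equation}
Let $K$ be regular and let $g$ be bounded and continuous. We say that an open set $G$ has \emph{mean curvature
at least $g$} if
\[
\dv\bigl(\nabla F(\nabla\varphi)\bigr)(x)\ge g(x)
\]
whenever $x\in\partial G$ and $\varphi$ is a $C^2$ function with $\varphi(x)=0$, $\nabla\varphi(x)\ne0$ and
$\{\varphi<0\}\subset G$ near $x$.

In the next two lemmas $K$ is regular, $G$ has finite measure and mean curvature at least $g$, and we write
$u=u_G$, $T=T_G$. If the minimum defining $u(y)$ is attained at exactly one point, we call that point $\pi(y)$.
The map $\pi$ is continuous on its domain, which is a Borel set.

Suppose $u$ is differentiable at $y\in G$, and let $x$ be a nearest point. Then $\rho(x-\cdot)$ touches $u$ from
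above at $y$, so $\nabla\rho(x-y)=-\nabla u(y)$. Hence $x$ is unique, and
\[
\pi(y)=y+u(y)\zeta(y),\qquad \zeta=\nabla F(-\nabla u)\in\partial K .
\]
The lines $t\mapsto\pi(y)-t\zeta(y)$ are the trajectories of the inward flow with normal speed $F(\nu)$. As
$\partial G$ may be rough, we run this flow backwards from the interior, using
\[
\Psi_s(y)=y+s\zeta(y),\qquad 0\le s<u(y).
\]

\begin{lemma}\label{lem:Jacobian}
The map $\Psi_s$ is injective, $u(\Psi_s(y))=u(y)-s$, and $\pi(\Psi_s(y))=\pi(y)$. For almost every $y\in G$, with
$r=u(y)$ and $\beta=g(\pi(y))$, we have $r\beta<m$ and
\begin{equation}\label{eq:Jac}
\det D\Psi_s(y)\ge\Bigl(\frac{1-(r-s)\beta/m}{1-r\beta/m}\Bigr)^m\qquad\text{for }0\le s<r .
\end{equation}
Here $D\Psi_s$ is the approximate differential.
\end{lemma}

\begin{proof}
Let $w=\Psi_s(y)$. Then $u(w)\le\rho(\pi(y)-w)=u(y)-s$ and $u(y)\le u(w)+s$, so $u(w)=u(y)-s$. If $x$ is a nearest point
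for $w$, then $\rho(x-y)\le u(w)+s=u(y)$, so $x=\pi(y)$. Thus $\pi(w)=\pi(y)$ and $\zeta(y)=(\pi(w)-w)/u(w)$. In
particular $w$ determines $y$.

Locally in $G$, the function $u$ is a minimum of functions $\rho(x-\cdot)$ with uniformly bounded Hessians, so it is
semiconcave. By Alexandrov's differentiability theorem \cite[Theorem 14.25]{Villani}, at almost every $y$ it has a second order
expansion, and $\nabla u$ has the corresponding first order expansion along the points where it exists. Fix such a $y$, and put
\[
x=\pi(y),\qquad p=-\nabla u(y),\qquad\zeta=\zeta(y).
\]
Then $F(p)=\ip{p}{\zeta}=1$. Choose a basis $e_1,\dots,e_m$ of $p^\perp$ such that
\[
D^2F(p)=\sum_ie_i\otimes e_i,\qquad -D^2u(y)(e_i,e_j)=k_i\delta_{ij}.
\]
Differentiating \eqref{eq:dual} gives $D^2\rho(\zeta)(e_i,e_j)=\delta_{ij}$. Since $\rho(x-\cdot)$ touches $u$ from above
at $y$, we have $1+rk_i\ge0$. The endomorphism $D\zeta=-D^2F(p)D^2u(y)$ has range in $p^\perp$ and maps $e_i$ to $k_ie_i$.
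Therefore
\begin{equation}\label{eq:det}
\det D\Psi_s(y)=\prod_i(1+sk_i).
\end{equation}

We next construct a test function at $x$. Let $\varepsilon>0$, $k_i^\varepsilon=k_i+\varepsilon$ and
$\kappa_i^\varepsilon=k_i^\varepsilon/(1+rk_i^\varepsilon)$. For small $v\in\R^m$, the expansion of $u$ shows that the point
\[
y_v=y+\sum_iv_ie_i-\frac12\Bigl(\sum_ik_i^\varepsilon v_i^2\Bigr)\zeta
\]
satisfies $u(y_v)\ge r$. Hence $\W(y_v,r)\subset G$. Write a point near $x$ as $\tilde x=x+\sum_i\xi_ie_i+t\zeta$, and take
$v_i=\xi_i/(1+rk_i^\varepsilon)$. As $(\xi,t)\to0$,
\begin{align*}
\rho(\tilde x-y_v)&=r+t+\frac12\sum_ik_i^\varepsilon v_i^2+\frac1{2r}\sum_i(\xi_i-v_i)^2+o(|\xi|^2)\\
&=r+t+\frac12\sum_i\kappa_i^\varepsilon\xi_i^2+o(|\xi|^2).
\end{align*}
So the function $\varphi=t+\frac12\sum_i(\kappa_i^\varepsilon+\varepsilon)\xi_i^2$ satisfies $\{\varphi<0\}\subset G$ near $x$.
Also $\nabla\varphi(x)=p$. The assumption on $G$ now gives
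\[
\sum_i(\kappa_i^\varepsilon+\varepsilon)\ge\beta .
\]
Each $\kappa_i^\varepsilon$ is less than $1/r$. Letting $\varepsilon\to0$, we conclude that $1+rk_i>0$ for all $i$, and that the
numbers $\kappa_i=k_i/(1+rk_i)$ satisfy
\[
\kappa_i<\frac1r,\qquad\sum_i\kappa_i\ge\beta .
\]
In particular $r\beta<m$.

Finally, $1+sk_i=(1-(r-s)\kappa_i)/(1-r\kappa_i)$. For $0<t\le r$, the function $\kappa\mapsto\kappa/(1-t\kappa)$ is increasing and
convex on $(-\infty,1/r)$. By \eqref{eq:det} and Jensen's inequality,
\[
\log\det D\Psi_s(y)=\int_{r-s}^r\sum_i\frac{\kappa_i}{1-t\kappa_i}\,dt\ge\int_{r-s}^r\frac{\beta}{1-t\beta/m}\,dt .
\]
This is \eqref{eq:Jac}.
\end{proof}

\begin{lemma}\label{lem:integrated}
Suppose $|g|\le M_0$ and $u\le R_1$. There are $s_0>0$ and $C_1$, depending only on $m$, $M_0$ and $R_1$, such that for
$0<s\le s_0$, $t_0\ge0$ and every Borel set $\Gamma\subset\partial G$,
\begin{equation}\label{eq:integrated}
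\bigl|\{u>t_0\}\cap\pi^{-1}(\Gamma)\bigr|
\le\frac1s\int_{\{0<u\le s\}\cap\pi^{-1}(\Gamma)}\bigl(I(t_0,T,g\circ\pi)+C_1s\bigr)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Choose $s_0\le1$ with $s_0M_0\le m/2$, and let $\mathcal L=\{0<u\le s\}\cap\pi^{-1}(\Gamma)$. For an integer $l\ge0$ let
\[
B_l=\{u>t_0\}\cap\{ls<u\le(l+1)s\}\cap\pi^{-1}(\Gamma).
\]
Up to a null set, $\Psi_{ls}$ maps $B_l$ injectively into $\mathcal L$. If $w=\Psi_{ls}(y)$, then
$u(y)=u(w)+\rho(w-y)$, so $t_0<u(w)+ls\le T(w)$. An approximately differentiable map is Lipschitz on each set of a countable partition
of its domain, up to a null set, so the area formula applies \cite[3.1.8 and 3.2.5]{Federer}. Together with \eqref{eq:Jac} it gives
\[
|B_l|\le\int_{\mathcal L}\mathbf 1_{\{t_0<u+ls\le T\}}\,
\frac{\bigl(1-(u+ls)\beta/m\bigr)_+^m}{(1-u\beta/m)^m}\,dx,\qquad\beta=g\circ\pi .
\]
On $\mathcal L$ the reciprocal of the denominator is at most $1+Cs$. After summation in $l$ and multiplication by $s$, the
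numerators form a Riemann sum of mesh $s$ for $I(t_0,T,\beta)$. The function $t\mapsto(1-t\beta/m)_+^m$ is bounded and Lipschitz on
$[0,R_1+1]$, uniformly for $|\beta|\le M_0$. So this sum is at most $I(t_0,T,\beta)+Cs$, and \eqref{eq:integrated} follows.
\end{proof}

We return to an arbitrary $K$. Regular bodies are dense among convex bodies \cite{Schneider}, so there are regular $K_j$ with
\[
K\subset K_j\subset(1+j^{-2})K,\qquad j=1,2,\dots
\]
Denote the associated objects by $F_j$, $\rho_j$, $P_j$. Let $Z$ be the field of Lemma \ref{lem:extension}, and set
\[
d=\dist(\cdot,\Omega),\qquad M=2\|\dv Z\|_\infty+2\|H\|_\infty+1 .
\]
For the rest of this section, $C$ denotes constants that depend only on $\Omega$, $K$ and $M$.

\begin{lemma}\label{lem:approx}
Let $h\in C_c(\R^{m+1})$ with $|h|\le\|H\|_\infty$, and put $g_j=h-\min\{jd,M\}$. There are open sets $G_j\supset\Omega$ such that:
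\begin{enumerate}
\item[(a)] $|G_j\setminus\Omega|\to0$, and for $0<\delta\le1$,
\[
\limsup_{j\to\infty}\,j\,\bigl|G_j\cap\{d\ge\delta/j\}\bigr|\le\frac C\delta\,\|H-h\|_{L^1(\Sigma)};
\]
\item[(b)] $G_j$ has mean curvature at least $g_j$ with respect to $K_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_j$ minimize
\[
P_j(E)-\int_Eg_j\,dx
\]
among the sets $E\supset\Omega$ of finite perimeter and finite measure. Since $g_j\le-1$ outside a bounded set, a minimizer exists by
the direct method. Let $G_j$ be the set of points having a neighborhood that is contained in $E_j$ up to a null set. Then $G_j$ is open,
$\Omega\subset G_j$, and $|G_j\setminus E_j|=0$.

(a) Comparison with $\Omega$ and Lemma \ref{lem:extension}(a) give
\[
P(\Omega)+\int_{E_j\setminus\Omega}\dv Z\,dx\le P(E_j)\le P_j(E_j)\le(1+j^{-2})P(\Omega)+\int_{E_j\setminus\Omega}g_j\,dx .
\]
Hence
\[
\int_{E_j\setminus\Omega}\min\{jd,M\}\,dx\le\int_{E_j\setminus\Omega}|\dv Z-h|\,dx+j^{-2}P(\Omega).
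\]
Where $d\ge M/j$ we have $|\dv Z-h|\le M/2=\frac12\min\{jd,M\}$. Absorbing this part on the left, we find
\[
\delta\,\bigl|E_j\cap\{d\ge\delta/j\}\bigr|\le2\int_{\{0<d<M/j\}}|\dv Z-h|\,dx+2j^{-2}P(\Omega).
\]
Lemma \ref{lem:extension}(b) gives the stated upper limit. Since $|\{0<d<1/j\}|\to0$ and $|\Sigma|=0$, it follows that
$|G_j\setminus\Omega|\to0$.

(b) Suppose the defining inequality fails for some $\varphi$ at $x\in\partial G_j$. Replace $\varphi$ by $\varphi+|\cdot-x|^4$, and put
$N=\nabla F_j(\nabla\varphi)$. On the closure of a small ball $B=B_r(x)$ we then have
\[
\nabla\varphi\ne0,\qquad\dv N<g_j,\qquad\{\varphi<|\cdot-x|^4\}\subset G_j .
\]
Fix $0<c<(r/2)^4$, and let $D=B\cap\{\varphi<c\}$ and $A=D\setminus E_j$. Up to a null set, $A\subset B_{r/2}(x)$.

By \cite[Theorem 16.3]{Maggi}, passing from $E_j$ to $E_j\cup D$ removes a part of $\partial^*E_j$ and adds a part of $\{\varphi=c\}$. Up to
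$\sigma$-null sets, these two parts make up $\partial^*A$. On the removed part, $\nu_A=-\nu_{E_j}$ and $-F_j(\nu_{E_j})\le\ip{N}{\nu_A}$, because
$N\in K_j$. On the added part, $\nu_A=\nabla\varphi/|\nabla\varphi|$ and $F_j(\nu_A)=\ip{N}{\nu_A}$. By minimality and the divergence theorem,
\[
\int_Ag_j\,dx\le P_j(E_j\cup D)-P_j(E_j)\le\int_A\dv N\,dx .
\]
Thus $|A|=0$. As $D$ is a neighborhood of $x$, this means $x\in G_j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:volume}]
Write $u=u_\Omega$ and $T=T_\Omega$. Fix $0<\delta\le1$ and a function $h$ as in Lemma \ref{lem:approx}. Let $u_j$, $T_j$ and
$\pi^{(j)}$ be the distance function, the ray length and the nearest point map of $G_j$ for the gauge $\rho_j$. Choose $R_0$ such that
$2K$ lies in the Euclidean ball of radius $R_0$ about the origin.

\medskip\noindent\textbf{Step 1: convergence of the distance functions.}
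Since $\Omega\subset G_j$, we have $u_j\ge u/(1+j^{-2})$. Given $\eta>0$, there is $c_\eta>0$ with $|B_\eta(x)\setminus\Omega|\ge c_\eta$ for all
$x\notin\Omega$. By Lemma \ref{lem:approx}(a), for large $j$ each of these balls contains a point outside $G_j$. As $\rho_j\le\rho$, this gives
$u_j\le u+C\eta$. Hence $u_j\to u$ uniformly. From \eqref{eq:uT} and compactness we then get
\begin{equation}\label{eq:Tlim}
\limsup_{j\to\infty}T_j\le T\qquad\text{pointwise}.
\end{equation}
For large $j$, Lemma \ref{lem:integrated} applies to $G_j$ with $M_0=2M$ and $R_1=\max u+1$. Its constants do not depend on $j$, $h$ or $\delta$.

Split $\partial G_j$ into $\Gamma_j=\partial G_j\cap\{d\le2\delta/j\}$ and $\Gamma_j'=\partial G_j\setminus\Gamma_j$.

\medskip\noindent\textbf{Step 2: rays issuing from $\Gamma'_j$.}
Apply \eqref{eq:integrated} to $\Gamma'_j$ with $t_0=0$ and $s=\delta/(R_0j)$. A point $y$ with $0<u_j(y)\le s$ and $\pi^{(j)}(y)\in\Gamma'_j$ is within
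Euclidean distance $\delta/j$ of $\Gamma_j'$. So it lies in $G_j\cap\{d\ge\delta/j\}$. The integrand in \eqref{eq:integrated} is bounded by $C$, and
Lemma \ref{lem:approx}(a) gives
\begin{equation}\label{eq:bad}
\limsup_{j\to\infty}\bigl|G_j\cap(\pi^{(j)})^{-1}(\Gamma_j')\bigr|\le\frac{C}{\delta^2}\,\|H-h\|_{L^1(\Sigma)} .
\end{equation}

\medskip\noindent\textbf{Step 3: rays issuing from $\Gamma_j$.}
Now fix $s\le s_0$, independent of $j$, and so small that $|h(x)-h(y)|\le\delta$ whenever $|x-y|\le R_0s$. If $0<u_j(y)\le s$ and
$\pi^{(j)}(y)\in\Gamma_j$, then $g_j(\pi^{(j)}(y))\ge h(y)-3\delta$. Apply \eqref{eq:integrated} to $\Gamma_j$. Using $|G_j\setminus\Omega|\to0$,
the convergence $u_j\to u$, \eqref{eq:Tlim} and Fatou's lemma, we obtain
\begin{equation}\label{eq:good}
\limsup_{j\to\infty}\bigl|\{u_j>t_0\}\cap(\pi^{(j)})^{-1}(\Gamma_j)\bigr|
\le\frac1s\int_{\Omega\cap\{u\le s\}}\bigl(I(t_0,T,h-3\delta)+C_1s\bigr)\,dx .
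\end{equation}

\medskip\noindent\textbf{Step 4: conclusion.}
The map $\pi^{(j)}$ is defined almost everywhere in $G_j$, and $|\{u>t_0\}|\le\liminf_j|\{u_j>t_0\}|$. Add \eqref{eq:bad} and \eqref{eq:good}, and let
$s\to0$. The function $I(t_0,T,h-3\delta)$ is bounded and upper semicontinuous, so Lemma \ref{lem:layer} yields
\[
|\{u>t_0\}|\le\int_\Sigma I(t_0,T,h-3\delta)\,d\sigma_F+\frac{C}{\delta^2}\,\|H-h\|_{L^1(\Sigma)} .
\]
Here $C$ is independent of $h$. Let $h\to H$ almost everywhere on $\Sigma$, keeping $|h|\le\|H\|_\infty$, and then let $\delta\to0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}--\ref{thm:HK}}\label{sec:4}

We start with the Heintze--Karcher inequality.

\begin{proof}[Proof of Theorem \ref{thm:HK}]
Both sides of \eqref{eq:HK} are additive over components, so we may assume that $\Omega$ is connected. Write $u=u_\Omega$, $T=T_\Omega$ and
$\ell=m/H$. Then
\[
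I(0,T,H)\le\int_0^\ell\Bigl(1-\frac t\ell\Bigr)^mdt=\frac{\ell}{m+1},
\]
with equality exactly when $T\ge\ell$. Proposition \ref{prop:volume} with $t_0=0$ gives \eqref{eq:HK}. By \eqref{eq:PW}, equality holds if
$\Omega=\W(a,r)$ and $H=m/r$.

\medskip\noindent\textbf{The equality case.}
Suppose equality holds, and put
\[
R=\max u,\qquad A=\{u=R\},\qquad\Sigma_R=\{x\in\Sigma:\ell(x)=R\}.
\]
The computation above shows that $\ell\le T\le R$ almost everywhere on $\Sigma$. Hence, for $0<r<R$,
\[
I(R-r,T,H)\le\mathbf 1_{\{\ell>R-r\}}\int_{R-r}^R\Bigl(1-\frac tR\Bigr)^mdt
=\mathbf 1_{\{\ell>R-r\}}\,\frac{r^{m+1}}{(m+1)R^m}.
\]
Let $a_1,\dots,a_N$ be distinct points of $A$. For small $r$, the sets $\W(a_i,r)$ are disjoint and contained in $\{u>R-r\}$. Proposition
\ref{prop:volume} with $t_0=R-r$ therefore gives
\[
N|K|r^{m+1}\le\frac{r^{m+1}}{(m+1)R^m}\,\sigma_F\bigl(\{\ell>R-r\}\bigr).
\]
Divide by $r^{m+1}$ and let $r\to0$. It follows that $A$ is finite and, by \eqref{eq:PW}, that
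\begin{equation}\label{eq:lower}
\sum_{a\in A}P(\W(a,R))\le\sigma_F(\Sigma_R).
\end{equation}

On the other hand, almost every $x\in\Sigma_R$ has $T(x)=R$, and so lies on $\partial\W(a,R)$ for some $a\in A$. Since $\W(a,R)\subset\Omega$, the outer
normals of $\W(a,R)$ and $\Omega$ agree almost everywhere on the intersection of their boundaries. Thus
\[
\sigma_F(\Sigma_R)\le\sum_{a\in A}\int_{\Sigma_R\cap\partial\W(a,R)}F(\nu_{\W(a,R)})\,d\sigma\le\sum_{a\in A}P(\W(a,R)).
\]
By \eqref{eq:lower} these are equalities. So for each $a\in A$, almost every point of $\partial\W(a,R)$ belongs to $\Sigma_R$. As $\Sigma$ is closed,
$\partial\W(a,R)\subset\Sigma$. Then $\W(a,R)$ is open and closed in $\Omega$. Hence $\Omega=\W(a,R)$, and $H=m/R$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega$ be critical. By Lemma \ref{lem:EL}, $\Sigma$ has constant mean curvature $\lambda$. By \eqref{eq:Mink},
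\[
mP(\Omega)=\lambda(m+1)|\Omega| .
\]
So $\lambda>0$, and equality holds in \eqref{eq:HK}. By Theorem \ref{thm:HK}, every component of $\Omega$ is a Wulff shape of radius $m/\lambda$.

Conversely, the boundary of a finite union of Wulff shapes of radius $r$ with disjoint closures has mean curvature $m/r$ by \eqref{eq:sym}. The union is
therefore critical by Lemma \ref{lem:EL}.
\end{proof}

For the remaining two theorems we must first show that $H$ is positive. The next lemma replaces the usual comparison at a farthest point.

\begin{lemma}\label{lem:far}
Assume $K=-K$, and let $R=\max_\Sigma\rho$. Let $\mathbb E_k$ denote the average over $\Sigma$ with respect to $e^{k\rho}\,d\sigma_F$. Then
\[
\mathbb E_k[HS]\ge m,\qquad0\le\mathbb E_k[S]\le R ,
\]
and, as $k\to\infty$,
\[
\mathbb E_k[R-\rho]\to0,\qquad\mathbb E_k[S^2]\to R^2 .
\]
\end{lemma}

\begin{proof}
Inequality \eqref{eq:wMink} with $\theta(t)=e^{kt}$ reads
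\[
m+k\,\mathbb E_k[\rho-|S|]\le\mathbb E_k[HS].
\]
This gives the first claim. Since $HS$ is bounded, it also gives $\mathbb E_k[\rho-|S|]\to0$. Every relatively open subset of $\Sigma$ has positive measure, so
$\mathbb E_k[R-\rho]\to0$. Hence $\mathbb E_k[S^2]\to R^2$. Finally, $S\le\rho\le R$ and
\[
\int_\Sigma e^{k\rho}S\,d\sigma_F=\int_\Omega(m+1+k\rho)e^{k\rho}\,dx>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:radial}]
By Lemma \ref{lem:far} and the continuity of $f$, we have $m\le f(R)\,\mathbb E_k[S]+o(1)$ with $0\le\mathbb E_k[S]\le R$. Thus $f(R)>0$. It follows that $H>0$,
and that $1/f$ is continuous and nondecreasing on $[0,R]$. Approximate $1/f$ uniformly on $[0,R]$ by smooth nondecreasing functions $\theta$, and drop the nonnegative second
term in \eqref{eq:wMink}. We obtain
\[
\int_\Sigma\frac mH\,d\sigma_F\le\int_\Sigma S\,d\sigma_F=(m+1)|\Omega| .
\]
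By Theorem \ref{thm:HK}, each component of $\Omega$ is a Wulff shape, and $f(\rho)$ is constant on its boundary.

If $f$ is strictly decreasing, then $\rho$ itself is constant on this boundary, so the component equals $\W(0,c)$ for some $c>0$. Any two such sets intersect, so there is
only one component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expander}]
Here $H=\lambda-S/2$, so that
\[
m-HS=q(S),\qquad q(t)=m-\lambda t+\tfrac12t^2 .
\]
By Lemma \ref{lem:far}, $m+\frac12\mathbb E_k[S^2]\le\lambda\,\mathbb E_k[S]$. Hence $\lambda>0$, and $q(R)\le0$ in the limit $k\to\infty$. So $q$ has real roots with
\[
0<t_1\le R\le t_2,\qquad t_1+t_2=2\lambda .
\]
Since $S\le R\le t_2$, we have $H\ge t_1/2>0$. Moreover
\[
q(S)=\tfrac12(S-t_1)(S-t_2),\qquad\frac1H-\frac2{t_2}=\frac{S-t_1}{t_2H}.
\]
By \eqref{eq:Mink}, $\int_\Sigma q(S)\,d\sigma_F=0$. Therefore
\[
\int_\Sigma\frac mH\,d\sigma_F-(m+1)|\Omega|
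=\int_\Sigma q(S)\Bigl(\frac1H-\frac2{t_2}\Bigr)d\sigma_F
=\int_\Sigma\frac{(S-t_1)^2(S-t_2)}{2t_2H}\,d\sigma_F\le0 .
\]
By Theorem \ref{thm:HK}, each component of $\Omega$ is a Wulff shape $\W(a,r)$, and $H$ is constant on its boundary. Hence so is
$S=r+\ip{a}{\nu}/F(\nu)$. The function $\ip{a}{\nu}/F(\nu)$ has zero integral over $\partial\W(a,r)$ with respect to $\sigma_F$, so $\ip{a}{\nu}=0$ almost everywhere there.
This gives
\[
|a|^2\,|\W(a,r)|=\int_{\partial\W(a,r)}\ip{a}{x}\ip{a}{\nu}\,d\sigma=0 .
\]
Thus every component is centered at the origin, and there is only one.
\end{proof}

\appendix
\section{The Heintze--Karcher inequality for rectangular crystals}\label{app}

We illustrate Theorem \ref{thm:HK} for the cube $K=[-1,1]^{m+1}$, where $F(\xi)=\sum_i|\xi_i|$. Let
\[
\Omega=\prod_{i=1}^{m+1}\Bigl(-\frac1{c_i},\frac1{c_i}\Bigr),\qquad c_i>0 .
\]
The linear field $Z=(c_1x_1,\dots,c_{m+1}x_{m+1})$ restricts to a Cahn--Hoffman field on $\Sigma$. By \eqref{eq:sym}, the mean curvature on the two facets
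$x_i=\pm1/c_i$ is $\sum_{j\ne i}c_j$. These two facets have total area $c_i|\Omega|$. Inequality \eqref{eq:HK} therefore becomes
\[
\sum_{i=1}^{m+1}\frac{c_i}{\sum_{j\ne i}c_j}\ge\frac{m+1}{m},
\]
which is Nesbitt's inequality. Equality holds exactly when all the $c_i$ coincide, that is, when $\Omega$ is a cube. Every facet here is flat, and its curvature is
determined by its size. This nonlocal behavior is the reason the pointwise argument of the smooth case does not apply to $\Sigma$ directly.

\end{document}
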